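\documentclass[3p,10pt,nopreprintline]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,tabularx,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\ddt}{\frac{\dd}{\dd t}}
\newcommand{\dds}{\frac{\dd}{\dd\tau}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\bt}{\bar\theta}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Tcal}{\mathcal T}
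\newcommand{\Wcal}{\mathcal W}
\allowdisplaybreaks

\begin{document}
\begin{frontmatter}
\title{Global smooth solutions to the Vlasov--Poisson--Landau system\\ with large data at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov--Poisson--Landau system with Coulomb collisions on the three-dimensional torus. The initial profile is any nonnegative Schwartz function with a Gaussian upper bound. It may be far from every Maxwellian, strongly inhomogeneous, and zero on open sets of positions. We prove that the solution is global and smooth once the profile is dilated in velocity to a sufficiently high temperature. The field may be repulsive, attractive or absent, so the inhomogeneous Landau--Coulomb equation is included. In scaled variables, the result holds whenever the collision frequency $\nu$ is small and the field strength is at most $c_0\nu^{1/3}$. The solution relaxes in three stages. The density becomes uniform on the time scale $1$, the distribution becomes homogeneous on the time scale $\nu^{-1/3}$, and it then follows the homogeneous Landau flow to a Maxwellian on the time scale $\nu^{-1}$. The proof combines an initial-layer estimate that allows vacuum, a transport multiplier that controls plasma echoes, and the Guillen--Silvestre theorem for the homogeneous equation.
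\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

A dilute plasma with Coulomb collisions is governed by the Vlasov--Poisson--Landau system. Its diffusion matrix is determined by the unknown, it degenerates at vacuum, and it competes with a quadratic reaction term. Global regularity for large inhomogeneous data is a long-standing question, even without the electric field. We answer it here under one hypothesis: the temperature is high in relation to the shape of the data.

Let $F(t,x,v)\geq0$ be the particle distribution, with $v\in\R^3$ and $x\in\T^3=(\R/2\pi\mathbb Z)^3$. The torus carries its normalized measure. We study
\begin{equation}\label{eq:physical}
 \partial_tF+v\cdot\nabla_xF+\sigma E[F]\cdot\nabla_vF=\kappa Q(F,F),
 \qquad
 E[F]=\nabla_x\Delta_x^{-1}\Bigl(\int F\dd v-\iint F\dd v\dd x\Bigr),
\end{equation}
where $\sigma\in\R$ and $\kappa>0$. The collision operator is
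\begin{equation}\label{eq:Q}
 Q(u,w)=\nabla_v\cdot J(u,w)=A[u]:\nabla_v^2w+uw,
 \qquad J(u,w)=A[u]\nabla_vw-b[u]w,
\end{equation}
and its coefficients are the velocity convolutions
\[
 A[u]=\frac1{8\pi|v|}\Bigl(I-\frac{v\otimes v}{|v|^2}\Bigr)*u,\qquad
 b[u]=\nabla_v\cdot A[u]=-\frac{v}{4\pi|v|^3}*u .
\]
Given a profile $f_0$ and a temperature $\bt>0$, we prescribe
\begin{equation}\label{eq:data}
 F(0,x,v)=\bt^{-3/2}f_0(x,\bt^{-1/2}v).
\end{equation}
The substitution $F=\bt^{-3/2}f(\bt^{1/2}t,x,\bt^{-1/2}v)$ gives
\begin{equation}\label{eq:VPL}
 \Tcal f+\ep E\cdot\nabla_vf=\nu Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where $\Tcal=\partial_t+v\cdot\nabla_x$, $E=E[f]$, and
\begin{equation}\label{eq:scaling}
 \ep=\sigma\bt^{-1},\qquad \nu=\kappa\bt^{-2}.
\end{equation}

Near a global Maxwellian the theory is well developed. Guo constructed global smooth solutions of the Landau equation \cite{Guo02} and of the Vlasov--Poisson--Landau system \cite{Guo12}. Carrapatoso and Mischler \cite{CM} allowed perturbations with polynomial tails, and Duan, Liu, Sakamoto and Strain \cite{DLSS} lowered the regularity. Near vacuum in the whole space, Luk \cite{Luk} treated moderately soft potentials, which do not include the Coulomb case.

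The weakly collisional regime is closest to our setting. Chaturvedi, Luk and Nguyen \cite{CLN} proved Landau damping and enhanced dissipation for Sobolev perturbations of a Maxwellian of size $c\nu^{1/3}$. This followed work of Bedrossian \cite{Bed} on Fokker--Planck collisions. Bedrossian, Zhao and Zi \cite{BZZ} considered small Gevrey perturbations, in connection with the collisionless theory of Mouhot and Villani \cite{MV}. These collisional results all concern solutions that stay near a Maxwellian.

For large data, the Landau equation has local smooth solutions \cite{HY,HST} and global renormalized solutions with a defect measure \cite{Vil}. When the data do not depend on $x$, Guillen and Silvestre \cite{GS} proved global regularity by showing that the Fisher information decreases. Convergence to equilibrium in that case is due to Carrapatoso, Desvillettes and He \cite{CDH}. The monotonicity argument does not carry over to the equation with transport. For the Boltzmann equation with angular cutoff, Arkeryd, Esposito and Pulvirenti \cite{AEP} introduced the method of perturbing a large homogeneous solution; see also \cite{GMM}. To our knowledge, global smooth solutions of \eqref{eq:physical} have not previously been obtained for data that are far from both equilibrium and homogeneity.

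Our starting point comes from fluid dynamics. Li, Lu and Shang \cite{LLS} proved global existence for the one-dimensional Navier--Stokes system with transport coefficients $\theta^\alpha$ and $\theta^\beta$. They fix the size of the data first and then take the temperature large. An initial layer brings the solution into a regime where a second, time-uniform estimate closes. Chen \cite{Chen} extended this approach to the Cauchy problem and to the Chapman--Enskog exponents. We use the same large parameter and the same two-stage scheme. At the kinetic level, however, large viscosity means a long mean free path, so the only dissipative term in \eqref{eq:VPL} becomes small. The strong damping has to be recovered from transport.

Three obstacles must be overcome. The inhomogeneous part of $f$ is of order one for a long time, so the nonlinearity cannot be absorbed by small amplitude. The velocity gradient grows to size $\nu^{-1/3}$, and the field acts on this gradient. Finally, the spatial average is far from equilibrium until times of order $\nu^{-1}$. We proceed as follows.
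\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item On the initial layer $t\leq\nu^{-1/12}$ the solution follows free transport. Afterwards, phase mixing keeps the \emph{coefficients} $A[f]$ and $b[f]$ close to those of a homogeneous solution, although $f$ itself is not yet close to it. We measure mixing with the vector field $\nabla_v+t\nabla_x$, as in \cite{Luk,CLN}.
\item Higher derivatives carry lower velocity weights, as in \cite{Guo12}. Together with (i), this makes the energy inequalities triangular, and they close at any amplitude.
\item A bounded Fourier multiplier supplies enhanced dissipation and controls the echoes. It is a ghost weight in the sense of Alinhac \cite{Ali}, adapted from the multipliers used for Couette flow by Bedrossian, Vicol and Wang \cite{BVW} and by Wei and Zhang \cite{WZ}.
\item The spatial average is compared with the solution of \cite{GS}. The linear stability of that solution follows from a splitting of the type used in \cite{Caf,GMM,CM}.
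\end{enumerate}

Section~\ref{sec:main} states the results. Section~\ref{sec:collision} contains the collision estimates and the local theory, and Section~\ref{sec:hom} treats the homogeneous flow. The estimates uniform in $\nu$ occupy Section~\ref{sec:uniform}. Global existence is deduced in Section~\ref{sec:construction} and relaxation in Section~\ref{sec:relaxation}.

\section{Main theorem}\label{sec:main}

We write $\bar u=\int_{\T^3}u\dd x$, $u_{\neq}=u-\bar u$ and $\jb v=(1+|v|^2)^{1/2}$. The $L^2$ norm is $\norm{\cdot}$. Put
\[
 Y=\nabla_v+t\nabla_x,\qquad Z=(\nabla_x,Y),\qquad u_\alpha=Z^\alpha u\quad(\alpha\in\mathbb N^6),
\]
and
\[
 \norm u_k=\norm{\jb v^ku},\qquad
 \norm u_{s,k}^2=\sum_{|\alpha|\leq s}\norm{u_\alpha}_k^2,\qquad
 \norm u_{*,k}^2=\norm u_{k-3/2}^2+\norm{\nabla_vu}_{k-3/2}^2 .
\]
Thus a single subscript always denotes a velocity weight. The inner product of $\norm\cdot_k$ is $(\cdot,\cdot)_k$. The Schwartz class on $\T^3\times\R^3$ is $\Scal$.

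\begin{definition}\label{def:smooth}
A smooth solution of \eqref{eq:VPL} on an interval $I\ni0$ is a nonnegative $f\in C^1(I;\Scal)$ that satisfies \eqref{eq:VPL} pointwise. It is global if $I=[0,\infty)$.
\end{definition}

\begin{theorem}[Global existence for large data]\label{thm:main}
Let $f_0$ satisfy the following conditions.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3.2em]
\item \emph{Regularity.} $f_0\in\Scal$ and $f_0\geq0$.
\item \emph{Tail of the average.} $\bar f_0(v)\leq C_*e^{-c_*|v|^2}$ for some $C_*,c_*>0$.
\item \emph{Normalization.} $\int\bar f_0\,(1,v,|v|^2)\dd v=(1,0,3)$.
\end{enumerate}
There are $\nu_0,c_0>0$, depending only on $f_0$, such that \eqref{eq:VPL} has a unique global smooth solution whenever
\begin{equation}\label{eq:regime}
 0<\nu\leq\nu_0,\qquad |\ep|\leq c_0\nu^{1/3}.
\end{equation}
In particular, for all $\sigma\in\R$ and $\kappa>0$ there is $\Theta_0=\Theta_0(f_0,\sigma,\kappa)$ such that \eqref{eq:physical}, \eqref{eq:data} has a unique global smooth solution for every $\bt\geq\Theta_0$.
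\end{theorem}

Let $G(\tau,v)$ solve the homogeneous problem
\begin{equation}\label{eq:hom}
 \partial_\tau G=Q(G,G),\qquad G(0)=\bar f_0 .
\end{equation}
The limiting Maxwellian is fixed by the total energy:
\begin{equation}\label{eq:lambda}
 M_\lambda(v)=\lambda^3(2\pi)^{-3/2}e^{-\lambda^2|v|^2/2},\qquad
 3\lambda^{-2}=3+\ep\norm{E[f_0]}^2 .
\end{equation}

\begin{theorem}[Landau damping, homogenization and relaxation]\label{thm:relax}
Let $r\geq1$ be an integer. There are $\nu_0,c_0,C>0$, depending only on $f_0$ and $r$, such that under \eqref{eq:regime} the solution satisfies, for all $t\geq0$,
\begin{align}
 \Bigl\|\int f(t)\dd v-1\Bigr\|_{L^\infty}+\norm{E(t)}_{L^\infty}&\leq C(1+t)^{-r},\label{eq:R1}\\
 \norm{f(t)-\bar f(t)}_6&\leq C(1+\nu^{1/3}t)^{-r},\label{eq:R2}\\
 \norm{\bar f(t)-G(\nu t)}_6&\leq C\nu^{1/6},\label{eq:R3}\\
 \norm{f(t)-M_\lambda}_6&\leq C(1+\nu t)^{-r}.\label{eq:R4}
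\end{align}
\end{theorem}

\begin{remark}[The data are large]
Condition (H3) only fixes units and a Galilean frame. Hence every nonzero, nonnegative $C_c^\infty$ profile is admissible after normalization; an example is a pair of opposing beams separated by vacuum. The density, the Mach number, the relative entropy and the distance $\norm{F(0)-\bar F(0)}_{L^1}$ do not depend on $\bt$. None of them has to be small.
\end{remark}

\begin{remark}[Scope of the results]
In the time variable of \eqref{eq:physical}, the rates in \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:R4} are $\bt^{1/2}$, $\bt^{-1/6}$ and $\bt^{-3/2}$. The last agrees with the fluid rate $\bt^{1-\alpha}$ of \cite{LLS} at the Coulomb viscosity exponent $\alpha=5/2$.

The threshold $\Theta_0$ depends on the profile. We do not prove regularity for all data at a fixed temperature. The product of coupling and amplitude allowed by \eqref{eq:regime} is of order $\nu^{1/3}$, as in \cite{CLN}. There the coupling is of order one and the amplitude is small, while here the roles are reversed. Neither theorem contains the other.
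\end{remark}

\begin{table}[!htbp]
\centering\footnotesize
\caption{Selected results on global smooth solutions with Coulomb collisions.}
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{\textwidth}{@{}lXlll@{}}
\toprule
Reference & Data & Field & Collision frequency & Vacuum regions\\
\midrule
Guo \cite{Guo02,Guo12} & Near a Maxwellian & Yes & Fixed & No\\
Carrapatoso--Mischler \cite{CM} & Near a Maxwellian & No & Fixed & No\\
Chaturvedi--Luk--Nguyen \cite{CLN} & Within $c\nu^{1/3}$ of a Maxwellian & Yes & Small & No\\
Guillen--Silvestre \cite{GS} & Large, independent of $x$ & No & Any & No\\
\textbf{Present work} & Large and inhomogeneous & Yes & Small & Yes\\
\bottomrule
\end{tabularx}
\end{table}

\section{Collision estimates and finite-time theory}\label{sec:collision}

The fields $Z$ commute with $\Tcal$ and with $\nabla_v$. They also satisfy
\[
 ZA[u]=A[Zu],\qquad Zb[u]=b[Zu],\qquad ZE[u]=E[Zu].
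\]
The change of variables $x\mapsto x+tv$ turns $Z$ into $(\nabla_x,\nabla_v)$. Sobolev embedding and weighted interpolation therefore hold uniformly in $t$:
\begin{gather}
 \sup\jb v^k|u|\leq C\norm u_{4,k},\label{eq:Sob}\\
 \norm u_{s,k}\leq C\norm u_{s',k'}^{1-\vartheta}\norm u_{s'',k''}^{\vartheta}
 \quad\text{if } s\leq(1-\vartheta)s'+\vartheta s'',\quad k\leq(1-\vartheta)k'+\vartheta k''.\label{eq:interp}
\end{gather}
Set $[u]=\norm{A[u]}_{L^\infty}+\norm{b[u]}_{L^\infty}$.

\begin{lemma}[Flux bounds]\label{lem:flux}
For $k\geq0$,
\begin{gather}
 \jb v|A[u]|+\jb v^2|b[u]|\leq C\norm u_{4,6},\label{eq:Ab}\\
 \norm{J(u,w)}_{k+3/2}\leq C[u]\,\norm w_{*,k+3},\label{eq:J1}\\
 \norm{J(u,w)}_{k+3/2}\leq C\norm u_2\sum_{|\gamma|\leq4}\norm{w_\gamma}_{*,k+3}.\label{eq:J2}
\end{gather}
Moreover, every vector field $J_0$ satisfies $|(\nabla_v\cdot J_0,q)_k|\leq C\norm{J_0}_{k+3/2}\norm q_{*,k}$.
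\end{lemma}

\begin{proof}
The kernels of $A$ and $b$ are bounded by $|v|^{-1}$ and $|v|^{-2}$. With \eqref{eq:Sob} this gives \eqref{eq:Ab}, and \eqref{eq:J1} is immediate. Since $|v|^{-1}\in L^2+L^\infty$ and $|v|^{-2}\in L^1+L^2$, we have at each $x$
\begin{equation}\label{eq:AL2}
 \norm{A[u]}_{L^\infty_v}+\norm{b[u]}_{L^2_v}\leq C\norm{\jb v^2u}_{L^2_v}.
\end{equation}
For \eqref{eq:J2}, put $\jb v^{k+3/2}\nabla_vw$ in $L^\infty_xL^2_v$ and $\jb v^{k+3/2}w$ in $L^\infty_{x,v}$. This costs at most four derivatives $Z$. The last assertion follows by integration by parts.
\end{proof}

Let $\varpi=\jb v^{2k}$. Integrating by parts and using $\nabla_v\cdot b[u]=-u$, we find
\begin{equation}\label{eq:diag}
 (Q(u,q),q)_k=-\iint\varpi\,A[u]\nabla_vq\cdot\nabla_vq+\iint\varpi\,V_k[u]\,q^2,
\end{equation}
where
\[
 V_k[u]=\frac{A[u]:\nabla_v^2\varpi+2b[u]\cdot\nabla_v\varpi}{2\varpi}+\frac u2 .
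\]
By \eqref{eq:Sob} and \eqref{eq:Ab},
\begin{equation}\label{eq:Vbound}
 |V_k[u]|\leq C\norm u_{4,6}\jb v^{-3}.
\end{equation}
The next lemma puts the usual ellipticity argument in a form that is stable under weak perturbations.

\begin{lemma}[Coercivity]\label{lem:coercive}
Let $\mathcal G$ be a bounded subset of $\Scal(\R^3)$ consisting of probability densities.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item There are $c>0$ and a bounded family $\mathcal F\subset W^{1,\infty}(\R^3)$ with two properties. First, $\int\phi g\dd v\geq1/2$ for all $\phi\in\mathcal F$ and $g\in\mathcal G$. Second, if $u\geq0$ and $\int\phi u\dd v\geq1/4$ for all $\phi\in\mathcal F$, then $A[u]\geq c\jb v^{-3}I$.
\item For each $k>0$ there are $c,C>0$ such that $V_k[g]\leq-c\jb v^{-3}+C\mathbf 1_{|v|\leq C}$ for all $g\in\mathcal G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each straight line $\ell$, choose a uniformly Lipschitz function $0\leq\phi_\ell\leq1$ that equals one on
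\[
 \{|v|\leq R,\ \operatorname{dist}(v,\ell)\geq2\delta\}
\]
and is supported in $\{|v|\leq2R,\ \operatorname{dist}(v,\ell)\geq\delta\}$. The first property holds if $R$ is large and then $\delta$ is small. For a unit vector $\xi$, take $\ell=v+\R\xi$. Then
\[
 A[u](v)\xi\cdot\xi=\int\frac{\operatorname{dist}(v_*,\ell)^2}{8\pi|v-v_*|^3}\,u(v_*)\dd v_*
 \geq\frac{\delta^2}{8\pi(|v|+2R)^3}\int\phi_\ell u\dd v_* .
\]
This proves (a).

Let $\hat v=v/|v|$. As $|v|\to\infty$, uniformly on $\mathcal G$,
\[
 |v|A[g]-\frac{I-\hat v\otimes\hat v}{8\pi}\to0,\qquad |v|^2b[g]+\frac{\hat v}{4\pi}\to0 .
\]
Hence $|v|^3V_k[g]\to(2k-4k)/(8\pi)<0$, which proves (b).
\end{proof}

The local theory uses only $A[f]\geq0$, so it allows vacuum. The double integration by parts in its proof also appears in \cite{HST}.

\begin{lemma}[Local solution and continuation]\label{lem:local}
Let $0\leq\nu\leq1$, $|\ep|\leq1$, and assume \textup{(H1)}. Then \eqref{eq:VPL} has a unique maximal smooth solution on some interval $[0,T^*)$. If $T^*<\infty$, then $\norm{f(t)}_{10,6}$ is unbounded on $[0,T^*)$. For $s\geq10$, $k\geq6$ and $s'=\max\{10,s-1\}$,
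\begin{equation}\label{eq:local}
 \ddt\norm f_{s,k}\leq C_{s,k}\bigl(\nu\jb t^2+|\ep|\jb t\bigr)
 \bigl(\norm f_{s',6}\norm f_{s,k}+\norm f_{s,6}\norm f_{s',k}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a given $u\geq0$, consider the linear equation
\begin{equation}\label{eq:linearized}
 \Tcal f+\ep E[u]\cdot\nabla_vf=\nu Q(u,f).
\end{equation}
Apply $Z^\alpha$ with $|\alpha|\leq s$, and test with $\varpi f_\alpha$. Each derivative $\nabla_v=Y-t\nabla_x$ costs one field $Z$ and a factor $\jb t$.

By \eqref{eq:diag} and \eqref{eq:Vbound}, the terms with undifferentiated coefficients are at most $C(\nu+|\ep|)\norm u_{4,6}\norm{f_\alpha}_k^2$. Suppose next that exactly one field $Z_i$ falls on $A[u]$, and write $f_\alpha=Z_iw$. Integration by parts in $v$ and then along $Z_i$ gives
\begin{align*}
 \iint\varpi\,(A[Z_iu]:\nabla_v^2w)\,Z_iw
 ={}&\frac12\iint Z_i\bigl(\varpi A[Z_iu]\bigr)\nabla_vw\cdot\nabla_vw\\
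 &-\iint\bigl(\nabla_v\cdot(\varpi A[Z_iu])\bigr)\cdot\nabla_vw\;Z_iw .
\end{align*}
This is at most $C\jb t^2\norm u_{6,6}\norm f_{s,k}^2$. The remaining terms have the forms
\[
 A[u_\beta]:\nabla_v^2f_{\alpha-\beta}\quad(|\beta|\geq2),\qquad
 E[u_\beta]\cdot\nabla_vf_{\alpha-\beta},\quad u_\beta f_{\alpha-\beta}\quad(|\beta|\geq1).
\]
Each factor carries at most $s$ derivatives. Put the factor with fewer derivatives in $L^\infty_x$, or in $L^\infty_{x,v}$ for the last product, and use \eqref{eq:AL2}. That factor then carries at most $s/2+4\leq s'$ derivatives. We obtain \eqref{eq:local} with $u$ in the first factor of each product.

To solve \eqref{eq:linearized}, pass to the coordinates $(x-tv,v)$ and add a small multiple of the full Laplacian. The resulting parabolic equation has smooth bounded coefficients, and it preserves rapid decay and nonnegativity. The estimate just proved lets us remove the regularization.

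Now iterate the map $u\mapsto f$. The iterates are bounded in $\norm\cdot_{10,6}$ on a short interval. They are then bounded on the same interval in every $\norm\cdot_{10,k}$, and by induction on $s$ in every $\norm\cdot_{s,k}$, because the estimate is linear in the highest norm. Moreover, on bounded time intervals,
\[
 \norm{Q(u,w)}_6+\norm{E[u]\cdot\nabla_vw}_6\leq C\norm u_6\norm w_{10,6}.
\]
So the iteration contracts in $\norm\cdot_6$ for short times. This gives existence and uniqueness. The same induction applied to \eqref{eq:local} gives the continuation criterion.
\end{proof}

Smooth solutions conserve the mass, the momentum and the total energy
\begin{equation}\label{eq:conserved}
 \iint|v|^2f\dd v\dd x+\ep\norm E^2 .
\end{equation}

\section{The homogeneous flow and its linear stability}\label{sec:hom}

All functions in this section are independent of $x$. We use the following published results.
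\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3.2em]
\item If the nonnegative datum is bounded by a Gaussian, then \eqref{eq:hom} has a global solution. It is bounded on finite time intervals and smooth for $\tau>0$, and its Fisher information $\int|\nabla G|^2/G\dd v$ is nonincreasing \cite[Theorem~1.2]{GS}. Bounded solutions of finite mass and energy are unique \cite{Fou}.
\item If the datum satisfies (H3) and has finite entropy and finite moments of all orders, then $\int G\log(G/M_1)\dd v\leq C_n(1+\tau)^{-n}$ for every $n$ \cite[Theorem~2]{CDH}.
\item Let $M$ be a Maxwellian and $Lu=Q(M,u)+Q(u,M)$. Then $L$ is symmetric in $L^2(M^{-1}\dd v)$. Let $\Pi$ be the orthogonal projection onto $\operatorname{span}\{M,vM,|v|^2M\}$. The form of $L$ is continuous for a Hilbert norm $|u|_M\geq c\norm{M^{-1/2}u}_{*,0}$, and \cite{Guo02}
\[
 -\int(Lu)\,u\,M^{-1}\dd v\geq c\,|(I-\Pi)u|_M^2 .
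\]
\end{enumerate}

\begin{lemma}[Uniform regularity]\label{lem:hom}
Under \textup{(H1)--(H3)}, for all $s,k,n$ there is $C$ such that
\[
 \norm{G(\tau)-M_1}_{s,k}\leq C(1+\tau)^{-n}\qquad(\tau\geq0).
\]
\end{lemma}

\begin{proof}
Let $G$ be the maximal solution from Lemma~\ref{lem:local}. By uniqueness it agrees with the solution in (P1). A nonnegative Schwartz function has finite Fisher information, since $|\nabla G|^2\leq CG\,(G+\sup_{B_1(v)}|\nabla^2G|)$. Thus (P1) and Sobolev's inequality for $\sqrt G$ bound $G$ in $L^3$ uniformly in time. It follows that $A[G]$ is bounded.

For $\varpi=\jb v^{2k}$ with an integer $k\geq1$,
\[
 \dds\int G\varpi=\int G\,\bigl(A[G]:\nabla^2\varpi+2b[G]\cdot\nabla\varpi\bigr)\leq C\int G\jb v^{2k-2}.
\]
Here the term with $b$ is nonpositive, by symmetrization and the convexity of $\varpi$. So each moment grows at most polynomially. By (P2), Pinsker's inequality and interpolation, every moment of $|G-M_1|$ is $O(\jb\tau^{-n})$ for all $n$. Interpolation with the $L^3$ bound gives
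\begin{equation}\label{eq:GL2}
 \norm{G-M_1}_k\leq C_{k,n}(1+\tau)^{-n}.
\end{equation}

Fix $s$ and $k$, and put $X=1+\norm G_{s+1,k-3/2}$. By \eqref{eq:GL2} and interpolation, every weighted Sobolev norm of $G$ of order $a<s+1$ is at most $CX^{a/(s+1)}$. The symbols of $A$ and $b$ are $O(|\eta|^{-2})$ and $O(|\eta|^{-1})$. Therefore
\[
 \norm{\nabla^iA[G]}_{L^\infty}\leq C\norm G_{H^{i-1/4}}\quad(i\geq1),\qquad
 \norm{\nabla^ib[G]}_{L^\infty}\leq C\norm G_{H^{i+3/4}}\quad(i\geq0).
\]
Consider the identity
\[
 \frac12\dds\norm G_{s,k}^2=-\sum_{|\alpha|\leq s}\int\partial^\alpha J(G,G)\cdot\nabla(\jb v^{2k}\partial^\alpha G).
\]
The choice of $R$ and $\delta$ in Lemma~\ref{lem:coercive}(a) needs only bounds on the energy and the $L^2$ norm. Hence the principal terms contribute at most $-cX^2+C$. Every other term is bounded by $CX$ times a product of norms of total order at most $s+3/4$. It is therefore at most $CX^{2-1/(4s+4)}$. Since also $\norm G_{s,k}\leq CX^{s/(s+1)}$, we obtain
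\[
 \dds\norm G_{s,k}^2+\norm G_{s,k}^2\leq C .
\]
So all norms are bounded and $T^*=\infty$. Interpolation with \eqref{eq:GL2} completes the proof.
\end{proof}

To match the conserved energy \eqref{eq:conserved}, we use the rescaled solution
\[
 g(\tau,v)=\lambda^3G(\lambda^3\tau,\lambda v),
\]
with $\lambda=1+O(\ep)$ as in \eqref{eq:lambda}. It solves $\partial_\tau g=Q(g,g)$ and converges to $M=M_\lambda$. By scaling, all constants below are uniform for $1/2\leq\lambda\leq2$. Lemma~\ref{lem:hom} bounds $\tau\partial_\tau G$ in $\Scal$, so
\begin{equation}\label{eq:gG}
 \sup_{\tau\geq0}\norm{g(\tau)-G(\tau)}_{s,k}\leq C_{s,k}|\ep| .
\end{equation}
Define
\[
 \Lcal u=Q(g,u)+Q(u,g),\qquad Pu=\int u\,(1,v,|v|^2)\dd v .
\]

\begin{lemma}[Linear stability]\label{lem:stable}
Let $k\geq6$. Suppose that $u\in C^1([\tau_0,\tau_1];\Scal)$, $\tau_0\geq0$, solves
\[
 \partial_\tau u=\Lcal u+R_0+\nabla_v\cdot R_1+R_2 .
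\]
Then, with $C$ independent of $\tau_0$ and $\tau_1$,
\begin{multline}\label{eq:stable}
 \sup_{[\tau_0,\tau_1]}\norm u_k^2+\int_{\tau_0}^{\tau_1}\norm u_{*,k}^2\dd\tau
 \leq C\norm{u(\tau_0)}_k^2+C\Bigl(\int_{\tau_0}^{\tau_1}\norm{R_2}_k\dd\tau\Bigr)^2\\
 +C\int_{\tau_0}^{\tau_1}\bigl(\norm{R_0}_{k+3/2}^2+\norm{R_1}_{k+3/2}^2+|Pu|^2\bigr)\dd\tau .
\end{multline}
\end{lemma}

\begin{proof}
By \eqref{eq:diag}, Lemma~\ref{lem:coercive} and \eqref{eq:J2},
\[
 (\Lcal u,u)_k\leq-c\norm u_{*,k}^2+C\norm u_2^2 .
\]
Gronwall's inequality then gives \eqref{eq:stable} on intervals of bounded length. It remains to treat large $\tau_0$. Since $k-3/2>2$, there is a nonnegative $B\in C_c^\infty(\R^3)$ such that
\[
 (\Lcal u-Bu,u)_k\leq-c\norm u_{*,k}^2 .
\]
Let $u^{(2)}$ be the variational solution in $L^2(M^{-1}\dd v)$ of
\[
 \partial_\tau u^{(2)}=(L-B)u^{(2)}+Bu,\qquad u^{(2)}(\tau_0)=0,
\]
and put $u^{(1)}=u-u^{(2)}$. Then
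\begin{align*}
 \partial_\tau u^{(1)}&=(\Lcal-B)u^{(1)}+(\Lcal-L)u^{(2)}+R_0+\nabla_v\cdot R_1+R_2,\\
 \partial_\tau u^{(2)}&=Lu^{(2)}+Bu^{(1)} .
\end{align*}
We have $|\Pi u^{(2)}|_M\leq C|Pu^{(2)}|\leq C|Pu|+C\norm{u^{(1)}}_{*,k}$. Thus (P3) gives
\[
 \dds\norm{M^{-1/2}u^{(2)}}^2+c|u^{(2)}|_M^2\leq C\norm{u^{(1)}}_{*,k}^2+C|Pu|^2 .
\]
The norm $|\cdot|_M$ dominates $\norm\cdot_{*,k+3}$. Lemmas~\ref{lem:flux} and \ref{lem:hom} therefore yield
\[
 \dds\norm{u^{(1)}}_k^2+c\norm{u^{(1)}}_{*,k}^2
 \leq\frac C{1+\tau_0}|u^{(2)}|_M^2+C\norm{R_0}_{k+3/2}^2+C\norm{R_1}_{k+3/2}^2+2\norm{R_2}_k\norm{u^{(1)}}_k .
\]
Add a small multiple of the first inequality to the second. For large $\tau_0$ both coupling terms are absorbed, and integration gives \eqref{eq:stable}.
\end{proof}

\section{Uniform estimates independent of the collision frequency}\label{sec:uniform}

Fix an integer $N\geq21$ and assume $|\ep|\leq\nu^{1/3}$. From now on $g$ is evaluated at $\tau=\nu t$. We write
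\[
 p=f-g,\qquad h=f_{\neq}=p_{\neq},\qquad k_j=6+3(N-j)\quad(0\leq j\leq N).
\]
The energy is
\[
 \Acal(t)=\sum_{|\alpha|\leq N}\norm{p_\alpha}_{k_{|\alpha|}}^2 .
\]
In particular, $\norm p_{j,k_j}^2\leq\Acal$ for $j\leq N$. The constants $c,C$ depend only on $f_0$ and $N$.

\subsection{Phase mixing and a transport multiplier}

\begin{lemma}[Phase mixing]\label{lem:mixing}
Let $\bar u=0$ and $t\geq1$. For integers $i\geq0$ and $\phi\in W^{1,\infty}(\R^3)$,
\begin{gather}
 \norm{E[u]}_{L^\infty}\leq Ct^{-i}\norm u_{i+1,2},\qquad
 \Bigl\|\int u\dd v\Bigr\|_{L^\infty}\leq Ct^{-i}\norm u_{i+2,2},\label{eq:mix1}\\
 \Bigl\|\int\phi u\dd v\Bigr\|_{L^\infty}\leq Ct^{-1}\norm\phi_{W^{1,\infty}}\norm u_{5,6},\qquad
 [u]\leq Ct^{-1/2}\norm u_{5,6}.\label{eq:mix2}
\end{gather}
\end{lemma}

\begin{proof}
The identity $t\nabla_x\int u\dd v=\int Yu\dd v$, Poincar\'e's inequality and Sobolev embedding give \eqref{eq:mix1}. Next,
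\[
 \int\phi u\dd v=t^{-1}\Delta_x^{-1}\nabla_x\cdot\int(\phi\,Yu+u\nabla_v\phi)\dd v .
\]
The operator $\Delta_x^{-1}\nabla_x$ has an integrable kernel, so it is bounded on $L^\infty(\T^3)$. With \eqref{eq:Sob} this proves the first bound in \eqref{eq:mix2}.

For the second, cut the kernels of $A$ and $b$ smoothly at distance $1/t$ from the singularity. The inner parts contribute at most $Ct^{-1}\norm u_{L^\infty}$. By the displayed identity, the outer parts contribute at most $Ct^{-1}\log(2+t)\norm u_{5,6}$.
\end{proof}

Let $(l,\eta)\in\mathbb Z^3\times\R^3$ be the Fourier variables of $(x,v)$, with the transform normalized to be unitary. Define the multiplier
\[
 m(t,l,\eta)=\mathbf 1_{l\neq0}\arctan\frac{\nu^{1/3}\,l\cdot\eta}{|l|^2}
 +\sum_{n\in\mathbb Z^3,\ n\neq l}\jb n^{-4}\arctan\frac{(l-n)\cdot(\eta+nt)}{|l-n|^2}
\]
and the norm
\[
 \norm u_\omega^2=\sum_l\int\omega\,|\hat u|^2\dd\eta,\qquad
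 \omega(t,l,\eta)=\sum_{n\neq l}\jb n^{-4}\jb{\eta+nt}^{-2}.
\]
The symbol $m$ is real, even in $(l,\eta)$, and bounded by an absolute constant. The operator $m$ commutes with $\nabla_v$ and is bounded for both $\norm\cdot$ and $\norm\cdot_\omega$.

\begin{lemma}[Transport dissipation and echoes]\label{lem:multiplier}
Every $u\in C^1(I;\Scal)$ satisfies
\begin{equation}\label{eq:ghost}
 \ddt(mu,u)_0+\nu^{1/3}\norm{u_{\neq}}^2+\norm u_\omega^2\leq\nu\norm{\nabla_vu}^2+2(\Tcal u,mu)_0 .
\end{equation}
If $\phi=\phi(x)$ has zero mean, then for every $\psi=\psi(x,v)$,
\begin{equation}\label{eq:echo}
 \Bigl|\iint\phi\,\psi\,u\dd v\dd x\Bigr|\leq C\norm\phi\,\norm\psi_{3,0}\,\norm u_\omega .
\end{equation}
In particular, for $k\geq6$,
\begin{equation}\label{eq:Eomega}
 \norm{E[q]}\leq C\norm{\jb v^{k-3/2}q}_\omega .
\end{equation}
\end{lemma}

\begin{proof}
In Fourier variables $\Tcal=\partial_t-l\cdot\nabla_\eta$. Hence
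\[
 \ddt(mu,u)_0=\sum_l\int(\partial_tm-l\cdot\nabla_\eta m)|\hat u|^2\dd\eta+2(\Tcal u,mu)_0 .
\]
The operator $\partial_t-l\cdot\nabla_\eta$ maps the argument of the first arctangent to $-\nu^{1/3}$, and each other argument to $-1$. Therefore
\[
 -(\partial_tm-l\cdot\nabla_\eta m)\geq\mathbf 1_{l\neq0}\frac{\nu^{1/3}}{1+\nu^{2/3}|\eta|^2}+\omega
 \geq\mathbf 1_{l\neq0}\,\nu^{1/3}-\nu|\eta|^2+\omega .
\]
This proves \eqref{eq:ghost}.

Since $\phi$ has zero mean, $\widehat{\phi\psi}(l,\eta)=\sum_{n\neq l}\hat\phi(l-n)\hat\psi(n,\eta)$. Cauchy--Schwarz in $(l,n,\eta)$ bounds the left side of \eqref{eq:echo} by
\[
 \Bigl(\sum_{l,n}\int|\hat\phi(l-n)|^2\jb n^4\jb{\eta+nt}^2|\hat\psi(n,\eta)|^2\dd\eta\Bigr)^{1/2}\norm u_\omega .
\]
The symbol of $Y$ at $(n,\eta)$ is $i(\eta+nt)$, so \eqref{eq:echo} follows. For \eqref{eq:Eomega}, take $\phi=(\int q\dd v)_{\neq}$, $\psi=\jb v^{3/2-k}$ and $u=\jb v^{k-3/2}q$.
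\end{proof}

For $6\leq k\leq k_0$, with $u=\jb v^{k-3/2}q$, we define
\begin{align*}
 \Wcal^k(q)&=\norm q_k^2+c_1(mu,u)_0,\\
 \Dcal^k(q)&=\nu\norm q_{*,k}^2+\nu^{1/3}\norm{u_{\neq}}^2+\norm u_\omega^2 .
\end{align*}
The constant $c_1>0$ is fixed in Lemma~\ref{lem:linear}. It is so small that $\frac12\norm q_k^2\leq\Wcal^k(q)\leq2\norm q_k^2$. Set
\[
 \Wcal_j=\sum_{|\alpha|=j}\Wcal^{k_j}(p_\alpha),\qquad
 \Dcal_j=\sum_{|\alpha|=j}\Dcal^{k_j}(p_\alpha),\qquad
 \Dcal=\sum_{j\leq N}\Dcal_j .
\]
The subscripts $<j$ and $\leq j$ denote partial sums.

\subsection{An initial layer for large data}

\begin{proposition}[Initial-layer estimate]\label{prop:layer}
Put $t_0=\nu^{-1/12}$. There is $K_0=K_0(f_0,N)$ such that, for small $\nu$, one has $T^*>t_0$ and
\begin{equation}\label{eq:entry}
 \Acal\leq K_0,\qquad \norm{\bar p}_6\leq C\nu^{1/6},\qquad
 |\ep|\norm{\nabla_vf}_{6,17}\leq C\nu^{1/4}\qquad\text{on }[0,t_0].
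\end{equation}
\end{proposition}

\begin{proof}
We have
\[
 \int_0^{t_0}\bigl(\nu\jb t^2+|\ep|\jb t\bigr)\dd t\leq C\nu^{1/6}.
\]
For small $\nu$, Lemma~\ref{lem:local} gives $T^*>t_0$ and $\norm{f(t)}_{N,k_0}\leq2\norm{f_0}_{N,k_0}$ on $[0,t_0]$. The first and third bounds follow, since $\nabla_v=Y-t\nabla_x$ and $|\ep|t_0\leq\nu^{1/4}$.

The equation also gives $\norm{\partial_t\bar f}_6\leq\norm{\Tcal f}_6\leq C(\nu\jb t^2+|\ep|\jb t)$. Hence $\norm{\bar f-\bar f_0}_6\leq C\nu^{1/6}$. Finally, $\norm{g-\bar f_0}_6\leq C(\nu t_0+|\ep|)$ by Lemma~\ref{lem:hom} and \eqref{eq:gG}.
\end{proof}

\subsection{High-temperature closure}

Let $K\geq K_0$ and $0<\delta_0\leq1$; both are chosen below. On an interval $[t_0,T]\subset[0,T^*)$ we make the bootstrap assumptions
\begin{equation}\label{eq:boot}
 \Acal(t)+\int_{t_0}^t\Dcal\dd t'\leq2K,\qquad
 \norm{\bar p}_6\leq2\nu^{1/8},\qquad
 |\ep|\norm{\nabla_vf}_{6,17}\leq2\delta_0 .
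\end{equation}
Constants that may depend on $K$ are written $C_K$. The symbol $o(1)$ denotes a quantity that tends to zero with $\nu$ for fixed $K$, uniformly in $T$. We always take $\nu$ small in terms of $K$.

Four consequences of \eqref{eq:boot} will be used. By \eqref{eq:interp}, and since $k_7+3/2<k_6$,
\begin{equation}\label{eq:meansmall}
 \norm{\bar p}_{8,6}+\norm{\bar p}_{5,k_7+3/2}=o(1).
\end{equation}
By Lemma~\ref{lem:mixing},
\begin{equation}\label{eq:mixed}
 \norm{E_\beta}_{L^\infty}\leq C_Kt^{|\beta|+1-N}\quad(|\beta|<N),\qquad
 [h_\beta]\leq C_Kt^{-1/2}\quad(|\beta|\leq4).
\end{equation}
Write $f=g+\bar p+h$ and recall that $t\geq\nu^{-1/12}$. Then \eqref{eq:Ab}, \eqref{eq:meansmall} and \eqref{eq:mixed} give
\begin{equation}\label{eq:coeff}
 [f_\beta]\leq[g_\beta]+o(1)\leq C\qquad(|\beta|\leq4).
\end{equation}
Likewise, \eqref{eq:mix2} gives $\int\phi f\dd v\geq1/2-o(1)$ for all $x$ and all $\phi$ in the family of Lemma~\ref{lem:coercive}. Since $f\geq0$, we conclude that
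\begin{equation}\label{eq:elliptic}
 A[f]\geq c\jb v^{-3}I .
\end{equation}
The constants in \eqref{eq:coeff} and \eqref{eq:elliptic} do not depend on $K$. This is what allows large data.

\begin{lemma}[Post-layer linear inequality]\label{lem:linear}
Assume \eqref{eq:boot} and $6\leq k\leq k_0$. Suppose that
\[
 \Tcal q+\ep E\cdot\nabla_vq=\nu Q(f,q)+\nu\nabla_v\cdot J_0+H+\sum_i\phi_i\psi_i,
\]
where each $\phi_i=\phi_i(t,x)$ has zero mean. Then, for a suitable $c_1=c_1(f_0,N)$,
\begin{multline}\label{eq:linear}
 \ddt\Wcal^k(q)+c\,\Dcal^k(q)\leq Ct^{-2}\norm q_k^2+C\nu\norm{\bar q}^2+C\nu\norm{J_0}_{k+3/2}^2\\
 +C\norm H_k\norm q_k+C\Bigl(\sum_i\norm{\phi_i}\norm{\psi_i}_{3,k+3/2}\Bigr)^2 .
\end{multline}
\end{lemma}

\begin{proof}
Let $u=\jb v^{k-3/2}q$. In \eqref{eq:diag} we split $V_k[f]=V_k[g]+V_k[\bar p]+V_k[h]$. The first part is controlled by Lemma~\ref{lem:coercive}(b). The second is $o(1)\jb v^{-3}$, by \eqref{eq:Vbound} and \eqref{eq:meansmall}. The third has zero mean in $x$, so
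\[
 \Bigl|\iint\varpi\,V_k[h]\,q^2\Bigr|=\Bigl|\iint\varpi\,V_k[h]\,q_{\neq}(q+\bar q)\Bigr|\leq C_K\norm{u_{\neq}}\norm u .
\]
Together with \eqref{eq:elliptic}, this yields
\[
 (Q(f,q),q)_k\leq-c\norm q_{*,k}^2+C\norm{\bar q}^2+C_K\norm{u_{\neq}}^2 .
\]
Put
\[
 \mathcal R=\nu\norm{J_0}_{k+3/2}\norm q_{*,k}+\norm H_k\norm q_k+\sum_i\norm{\phi_i}\norm{\psi_i}_{3,k+3/2}\norm u_\omega .
\]
Test the equation with $\jb v^{2k}q=\jb v^{k+3/2}u$ and use \eqref{eq:echo}. We obtain
\begin{equation}\label{eq:first}
 \ddt\norm q_k^2+c\nu\norm q_{*,k}^2\leq C\nu\norm{\bar q}^2+C_K\nu\norm{u_{\neq}}^2+C|\ep|\norm E_{L^\infty}\norm q_k^2+C\mathcal R .
\end{equation}

Next apply \eqref{eq:ghost}, which amounts to testing with $\jb v^{k-3/2}mu$. Observe that
\[
 \norm{mu}+\norm{\nabla_vmu}\leq C\norm q_{*,k},\qquad \norm{mu}\leq C\norm q_k,\qquad \norm{mu}_\omega\leq C\norm u_\omega .
\]
After integration by parts, the collision term is at most $C\nu[f]\norm q_{*,k}^2$. The term $\ep E\cdot\nabla_vq$ contributes at most $C|\ep|\norm E_{L^\infty}\norm q_{*,k}\norm q_k$. The sources contribute at most $C\mathcal R$. By \eqref{eq:coeff} and Young's inequality,
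\begin{equation}\label{eq:second}
 \ddt(mu,u)_0+\nu^{1/3}\norm{u_{\neq}}^2+\norm u_\omega^2
 \leq C\nu\norm q_{*,k}^2+C\frac{\ep^2}{\nu}\norm E_{L^\infty}^2\norm q_k^2+C\mathcal R .
\end{equation}

Add $c_1$ times \eqref{eq:second} to \eqref{eq:first}. Choose $c_1$ so that the first term on the right of \eqref{eq:second} is absorbed; this choice does not involve $K$. For small $\nu$, the term $C_K\nu\norm{u_{\neq}}^2$ is absorbed by $c_1\nu^{1/3}\norm{u_{\neq}}^2$. Since $\ep^2/\nu\leq\nu^{-1/3}\leq t^4$, estimate \eqref{eq:mixed} gives
\[
 |\ep|\norm E_{L^\infty}+\frac{\ep^2}\nu\norm E_{L^\infty}^2\leq C_Kt^{-20}\leq t^{-2}.
\]
Young's inequality applied to $\mathcal R$ completes the proof.
\end{proof}

\begin{proposition}[Post-layer estimate]\label{prop:post}
There are $K\geq K_0$ and $\delta_0,c_0,\nu_0\in(0,1]$, depending only on $f_0$ and $N$, with the following property. If \eqref{eq:regime} holds and \eqref{eq:boot} holds on $[t_0,T]$, then \eqref{eq:boot} holds there with each right side halved. Moreover,
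\begin{equation}\label{eq:post}
 \norm{\bar p}_6\leq C_K\nu^{1/6},\qquad
 \norm{\nabla_xf}_6\leq C_K(1+\nu^{1/3}t)^{1-N}\qquad\text{on }[t_0,T].
\end{equation}
\end{proposition}

\begin{proof}
The perturbation solves
\begin{equation}\label{eq:p}
 \Tcal p+\ep E\cdot\nabla_vf=\nu Q(f,p)+\nu Q(p,g).
\end{equation}

\emph{Step 1. The spatial average.}
Averaging \eqref{eq:p} gives, in the time $\tau=\nu t$,
\begin{equation}\label{eq:mean}
 \partial_\tau\bar p=\Lcal\bar p+\nabla_v\cdot\bigl(J(\bar p,\bar p)+\overline{J(h,h)}\bigr)-\frac\ep\nu\,\overline{Y\cdot(Eh)} .
\end{equation}
We have used that $\nabla_v$ and $Y$ agree after averaging in $x$. By the conservation laws and \eqref{eq:lambda},
\begin{equation}\label{eq:P}
 P\bar p=(0,0,-\ep\norm E^2).
\end{equation}
By \eqref{eq:J2} and \eqref{eq:meansmall},
\begin{equation}\label{eq:quad}
 \norm{J(\bar p,\bar p)}_{k+3/2}\leq o(1)\norm{\bar p}_{*,k}\qquad(6\leq k\leq k_7).
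\end{equation}
Next, \eqref{eq:J1} and \eqref{eq:mixed} give $\norm{J(h,h)}_{15/2}^2\leq C_Kt^{-1}\norm h_{*,9}^2$. For $t\leq\nu^{-1/3}$ we use $\norm h_{*,9}\leq C_Kt$, and for later times $\nu\norm h_{*,9}^2\leq\Dcal_0$. This yields
\[
 \nu\int_{t_0}^T\norm{J(h,h)}_{15/2}^2\dd t\leq C_K\nu^{1/3}.
\]
Also, by \eqref{eq:mixed},
\[
 |\ep|\int_{t_0}^T\norm{Y\cdot(Eh)}_6\dd t\leq C_K|\ep|,\qquad
 \nu\int_{t_0}^T|P\bar p|^2\dd t\leq C_K\nu .
\]
Apply Lemma~\ref{lem:stable} with $k=6$, use \eqref{eq:entry}, and absorb \eqref{eq:quad}. We obtain
\begin{equation}\label{eq:meanbound}
 \sup_{[t_0,T]}\norm{\bar p}_6^2+\nu\int_{t_0}^T\norm{\bar p}_{*,6}^2\dd t\leq C_K\nu^{1/3}\leq\nu^{1/4}.
\end{equation}
This improves the second assumption in \eqref{eq:boot} and proves the first bound in \eqref{eq:post}.

\emph{Step 2. The energy hierarchy.}
Let $|\alpha|=j\leq N$, $k=k_j$ and $q=p_\alpha$. Applying $Z^\alpha$ to \eqref{eq:p} gives the equation of Lemma~\ref{lem:linear} with
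\begin{align*}
 J_0&=\sum_{0\neq\beta\leq\alpha}\binom\alpha\beta J(f_\beta,p_{\alpha-\beta})+\sum_{\beta\leq\alpha}\binom\alpha\beta J(p_\beta,g_{\alpha-\beta}),\\
 H&=-\ep E\cdot\nabla_vg_\alpha-\ep\sum_{\substack{\beta\leq\alpha\\1\leq|\beta|\leq N-4}}\binom\alpha\beta E_\beta\cdot\nabla_vf_{\alpha-\beta},\\
 \sum_i\phi_i\psi_i&=-\sum_{\substack{\beta\leq\alpha\\|\beta|\geq N-3}}\binom\alpha\beta E_\beta\cdot\bigl(\ep\nabla_vf_{\alpha-\beta}\bigr).
\end{align*}

We begin with the first sum in $J_0$, and recall that $k+3=k_{j-1}$. If $1\leq|\beta|\leq4$, then \eqref{eq:J1} and \eqref{eq:coeff} give
\[
 \nu\norm{J(f_\beta,p_{\alpha-\beta})}_{k+3/2}^2\leq C\Dcal_{<j}.
\]
If $|\beta|\geq5$, write $f_\beta=g_\beta+p_\beta$. The part with $g_\beta$ obeys the same bound. For the other part, $|\alpha-\beta|+4\leq j-1$, so \eqref{eq:J2} gives
\[
 \nu\norm{J(p_\beta,p_{\alpha-\beta})}_{k+3/2}^2\leq C\Wcal_{\leq j}\Dcal_{<j}.
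\]

By \eqref{eq:J2}, the second sum in $J_0$ and the term $\nu\norm{\bar q}^2$ in \eqref{eq:linear} contribute at most
\[
 C\nu\sum_{\beta\leq\alpha}\norm{p_\beta}_2^2\leq C\Dcal_{<j}+C\nu^{2/3}\Dcal_j+C\nu\norm{\bar q}_2^2 .
\]
For $j\geq1$, the function $\bar q$ is either zero or a $v$-derivative of some $\bar p_\gamma$ with $|\gamma|=j-1$. In that case $\nu\norm{\bar q}_2^2\leq\Dcal_{j-1}$. For $j=0$ we have $\norm{\bar q}_2\leq\norm{\bar p}_{*,6}$.

In $H$ we have $\norm{E_\beta}_{L^\infty}\leq C_Kt^{-3}$ and $\norm{\nabla_vf_{\alpha-\beta}}_k\leq C_Kt$. Therefore
\[
 \norm H_k\norm q_k\leq C_K|\ep|t^{-2}\leq t^{-2}.
\]
In the last sum, $|\alpha-\beta|\leq3$ and $k\leq k_{N-3}=15$. By \eqref{eq:Eomega} and the third assumption in \eqref{eq:boot},
\[
 \norm{E_\beta}^2\,\norm{\ep\nabla_vf_{\alpha-\beta}}_{3,k+3/2}^2\leq C\delta_0^2\,\Dcal_{\leq j}.
\]

Now sum over $|\alpha|=j$. If $\delta_0$ is small in terms of $f_0$ and $N$, and $\nu$ is small, the terms containing $\Dcal_j$ are absorbed. We arrive at
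\begin{equation}\label{eq:hierarchy}
 \Wcal_j'+c\,\Dcal_j\leq C(1+\Wcal_{\leq j})(\Dcal_{<j}+t^{-2})+C\nu\norm{\bar p}_{*,6}^2 .
\end{equation}
This system is triangular. By \eqref{eq:entry}, $\Wcal_{\leq N}(t_0)\leq2K_0$. By \eqref{eq:meanbound}, the last term has integral at most $C$. Gronwall's inequality and induction on $j$ give
\[
 \sup_{[t_0,T]}\Wcal_j+\int_{t_0}^T\Dcal_j\dd t\leq C\qquad(0\leq j\leq N).
\]
Hence $\sup\Acal+\int_{t_0}^T\Dcal\dd t\leq K_1$, where $K_1$ depends only on $f_0$ and $N$. We fix $K=\max\{K_0,K_1\}$. This improves the first assumption in \eqref{eq:boot}.

\emph{Step 3. Enhanced dissipation.}
The function $q=\partial_{x_i}f=\partial_{x_i}p$ has zero mean and solves
\[
 \Tcal q+\ep E\cdot\nabla_vq=\nu Q(f,q)+\nu\nabla_v\cdot J(q,f)-E[q]\cdot(\ep\nabla_vf).
\]
By \eqref{eq:J2}, \eqref{eq:Eomega} and \eqref{eq:boot},
\[
 \nu\norm{J(q,f)}_{15/2}^2\leq C(\nu+\Dcal_{\leq4})\norm q_2^2,\qquad
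 \norm{E[q]}^2\norm{\ep\nabla_vf}_{3,15/2}^2\leq C\delta_0^2\,\Dcal^6(q).
\]
Apply Lemma~\ref{lem:linear} with $k=6$. Decreasing $\delta_0$ if necessary, we find
\[
 \ddt\Wcal^6(q)+c\nu^{1/3}\norm q_{9/2}^2\leq C(t^{-2}+\Dcal_{\leq4})\Wcal^6(q).
\]
Since $\norm q_{k_1}\leq C_K$ and $k_1-6=3(N-1)$, H\"older's inequality gives
\[
 \Wcal^6(q)^{1+1/(2N-2)}\leq C_K\norm q_{9/2}^2 .
\]
The factor $t^{-2}+\Dcal_{\leq4}$ has integral at most $C_K$. Integrating the differential inequality yields
\[
 \Wcal^6(q)\leq C_K\bigl(1+\nu^{1/3}(t-t_0)\bigr)^{2-2N}.
\]
As $\nu^{1/3}t_0\leq1$, the second bound in \eqref{eq:post} follows.

\emph{Step 4. The velocity gradient.}
Since $N\geq21$, we have $k_{13}\geq28$. By \eqref{eq:interp} and Step~3,
\[
 \norm{\nabla_xf}_{6,17}\leq C\norm{\nabla_xp}_6^{1/2}\norm{\nabla_xp}_{12,28}^{1/2}\leq C_K(1+\nu^{1/3}t)^{-1}.
\]
Using $\nabla_v=Y-t\nabla_x$, we conclude that
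\[
 |\ep|\norm{\nabla_vf}_{6,17}\leq C|\ep|\bigl(\norm f_{7,17}+t\norm{\nabla_xf}_{6,17}\bigr)\leq C_K|\ep|\nu^{-1/3}\leq C_Kc_0 .
\]
Choose $c_0$ so that $C_Kc_0\leq\delta_0$. This improves the third assumption in \eqref{eq:boot}.

The constants were fixed in the order $c_1$, $\delta_0$, $K$, $c_0$, $\nu_0$. Each depends only on $f_0$, $N$ and the earlier ones.
\end{proof}

\section{Construction and continuation}\label{sec:construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix any $N\geq21$ and take the constants of Proposition~\ref{prop:post}. Let $f$ be the maximal solution of Lemma~\ref{lem:local}. After decreasing $\nu_0$, Proposition~\ref{prop:layer} shows that $T^*>t_0$ and that \eqref{eq:boot} holds strictly at $t_0$. The quantities in \eqref{eq:boot} are continuous in time. By Proposition~\ref{prop:post}, \eqref{eq:boot} therefore holds on all of $[t_0,T^*)$. In particular $\norm f_{10,6}$ is bounded, so $T^*=\infty$. We have also shown that
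\begin{equation}\label{eq:global}
 \sup_{t\geq0}\Acal(t)+\int_{t_0}^\infty\Dcal\dd t\leq C .
\end{equation}

Under \eqref{eq:scaling}, both $\nu$ and $|\ep|\nu^{-1/3}=|\sigma|\kappa^{-1/3}\bt^{-1/3}$ tend to zero as $\bt\to\infty$. Hence \eqref{eq:regime} holds for all large $\bt$.
\end{proof}

\section{Homogenization and relaxation to equilibrium}\label{sec:relaxation}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
Take $N=\max\{21,r+6\}$ in the preceding argument. The number $K$ is now fixed, so we write $C$ for $C_K$. Estimate \eqref{eq:R1} follows from \eqref{eq:global}, together with \eqref{eq:mix1} for $t\geq1$. Estimates \eqref{eq:R2} and \eqref{eq:R3} follow from \eqref{eq:entry}, \eqref{eq:post}, \eqref{eq:gG} and Poincar\'e's inequality.

For \eqref{eq:R4} we trade velocity weights for decay in $\tau=\nu t$. For $0\leq i\leq N-6$, put $u^i=(1+\tau)^i\bar p$. We claim that
\begin{equation}\label{eq:claim}
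 \sup_{\tau\geq\nu t_0}\norm{u^i}_{k_{i+6}}^2+\int_{\nu t_0}^\infty\norm{u^i}_{*,k_{i+6}}^2\dd\tau\leq C .
\end{equation}
For $i=0$ this is contained in \eqref{eq:global}. Let $i\geq1$, assume the claim for $i-1$, and put $k=k_{i+6}\in[6,k_7]$. By \eqref{eq:mean}, $u^i$ solves the equation of Lemma~\ref{lem:stable} with
\begin{gather*}
 R_0=i\,u^{i-1},\qquad R_1=(1+\tau)^i\bigl(J(\bar p,\bar p)+\overline{J(h,h)}\bigr),\\
 R_2=-\frac\ep\nu(1+\tau)^i\,\overline{Y\cdot(Eh)} .
\end{gather*}
We estimate these sources on a finite time interval.

First, $\norm{R_0}_{k+3/2}\leq C\norm{u^{i-1}}_{*,k+3}$, which is square integrable by the induction hypothesis. By \eqref{eq:quad}, the first part of $R_1$ is bounded by $o(1)\norm{u^i}_{*,k}$ and is absorbed. For the second part, \eqref{eq:J2}, \eqref{eq:post} and $\nu\leq\nu^{1/3}$ give
\[
 \int(1+\tau)^{2i}\norm{J(h,h)}_{k+3/2}^2\dd\tau
 \leq C\sup_{t\geq t_0}\bigl((1+\nu t)^{2i}\norm h_2^2\bigr)\int_{t_0}^\infty\Dcal_{\leq4}\dd t\leq C .
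\]
Finally, \eqref{eq:mixed} and \eqref{eq:P} give
\[
 \int\norm{R_2}_k\dd\tau\leq C\int_1^\infty t^{i+2-N}\dd t\leq C,\qquad
 \int|Pu^i|^2\dd\tau\leq C\int_1^\infty t^{2i+4-4N}\dd t\leq C .
\]
These bounds do not depend on the interval, so Lemma~\ref{lem:stable} proves \eqref{eq:claim}.

With $i=N-6$, and with \eqref{eq:entry} on $[0,t_0]$, we obtain $\norm{\bar p}_6\leq C(1+\nu t)^{-r}$ for all $t\geq0$. Now write
\[
 f-M_\lambda=h+\bar p+(g-M_\lambda).
\]
The first term is controlled by \eqref{eq:R2} and the last by Lemma~\ref{lem:hom}. This proves \eqref{eq:R4}.
\end{proof}

\end{document}
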